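\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pa}{\parallel}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

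\begin{document}

\title[Polyhedral K\"ahler metrics on projective space]{Polyhedral K\"ahler metrics on projective space \\ {\small Rigidity, descent and the CAT(0) ramification}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Panov and Petrunin conjectured that a non-negatively curved polyhedral K\"ahler metric on $\IC\IP^m$, singular along a hyperplane arrangement, has $\CAT(0)$ ramification and aspherical regular locus. They proved this for $m=2$. We prove it for all $m\geq 3$. We first show that every irreducible Dunkl system of dimension at least three is rigid and carries flat Hermitian forms. These forms give a family of cone metrics whose links decrease monotonically to a point. We conclude with a metric descent resembling the one by which Broomhead, Pauksztello and Ploog contract the complex of silting pairs.
\end{abstract}

\maketitle

{\small\setcounter{tocdepth}{1}\tableofcontents}

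\section*{Introduction}

\noindent
A \emph{polyhedral K\"ahler metric} on a complex manifold is a metric glued from Euclidean simplices which is K\"ahler on its regular locus; see \cite{Panov,dBP-CP}. We consider those on $\IC\IP^m$ which have non-negative curvature and are singular along hyperplanes. They stand out for three reasons:
\begin{itemize}
\item their existence is decided by numerical conditions on the intersection lattice \cite{dBP-CP};
\item they include the parabolic structures of Couwenberg, Heckman and Looijenga \cite{CHL};
\item their definition involves neither a symmetry group nor a real structure.
\end{itemize}
The \emph{ramification} of such a space is the metric completion of the universal cover of its regular locus. Panov and Petrunin \cite[Conjecture 2.2]{PP} conjectured that it is $\CAT(0)$ and that the inclusion of the universal cover is a homotopy equivalence. They settled the case $m=2$. Theorem~\ref{thm:main} settles all $m\geq3$. We read the words `complex hyperplane' in the conjecture as referring to the complex structure for which the metric is K\"ahler. Singular sets which are only known to be homeomorphic to an arrangement are not discussed.

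\medskip
\noindent{\it Geometric aspects: ramified cones.}
The conjecture is a local problem about cones. One must show that the ramified link of each cone is $\CAT(1)$. This is a global condition on curves of length less than $2\pi$, and the proof in \cite{PP} verifies it by means special to surfaces. In Theorem~\ref{thm:cones} we verify it in every dimension, for a whole one-parameter family of cone metrics at once. The first member of the family is the Euclidean metric. Hence we also obtain \cite[Conjecture 2.3]{PP} for Dunkl arrangements, though not for the wider class considered there.

\medskip
\noindent{\it Combinatorial aspects: Dunkl systems.}
A Dunkl system is a weighted arrangement in a Hermitian space which is balanced at each flat of codimension two. It carries a pencil of flat connections. To get metrics from these, one needs flat Hermitian forms. Such forms are constructed in \cite{CHL} for reflection and Lauricella systems, but they do not exist for a general Dunkl system in dimension two \cite{dBP-Dunkl}.

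We show that dimension two is the only exception. In higher dimension, irreducible Dunkl systems admit no deformations with fixed weights (Theorem~\ref{thm:rigid}), and this forces the forms to exist (Theorem~\ref{thm:unitary}). One consequence is a criterion for asphericity which depends only on the intersection lattice (Corollary~\ref{cor:lattice}).

\medskip
\noindent{\it The connection.}
The scheme of the proof resembles that of \cite[Theorem 7.1]{BPP}. There, a sphere in the complex of silting pairs is first trapped in an interval of a partial order. It is then moved downwards by mutations which respect the bound, until it lies in a single cell. We use the pointwise order on the metrics of a fixed link. Mutation corresponds to a flow which decreases the cone angles, and the final cell to a convex ball. Since no length ever increases (Theorem~\ref{thm:flow}), short curves stay short. The descent therefore yields a curvature bound as well as contractibility (Theorem~\ref{thm:descent}). No categorical result is needed.

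\medskip
\noindent{\it Relationship with earlier work.}
The study of these ramifications goes back to Charney and Davis \cite{CD} and Allcock \cite{Allcock}, whose conjectures concern Coxeter arrangements; see \cite{GH,PP2} for recent work. Reflection arrangements are examples of Dunkl systems, and their asphericity is due to Deligne and Bessis \cite{Deligne,Bessis}. Our subject is the general case, with cone angles and without a group.

Proposition~\ref{prop:numerical} is due to de Borbon and Panov \cite{dBP-H}. The local product structure, and the signature of the Hermitian forms once they exist, go back to \cite{CHL}; see also \cite{dBP-cones}. We include proofs because we need control of the parameter. Lemma~\ref{lem:garland} is in the style of Garland's vanishing method \cite{Garland}. Lemma~\ref{lem:hodge} is a form of the Hodge--Riemann relations, the flow is a variant of Moser's trick, and Lemma~\ref{lem:straighten} is a version of Bowditch's theory of short homotopies \cite{Bowditch}.

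\section{Preliminaries}

\noindent
Here we fix notation and state the results which we quote. The letters $c$ and $C$ denote constants which may change from line to line.

\subsection{Arrangements} \label{sub:arr}
Let $\cH$ be a finite set of linear hyperplanes $H=\ker\alpha_H$ in a complex vector space $V$ of dimension $n$, with complement $M$. A \emph{flat} is an intersection of members of $\cH$. A flat of codimension two is \emph{double} if it lies in exactly two members, and \emph{multiple} otherwise. Given $A_H\in\End V$, put $K_L=\sum_{H\supset L}A_H$. The connection $d-\sum A_H\,d\alpha_H/\alpha_H$ is flat if and only if
\begin{equation}\label{eq:flat}
[A_H,K_L]=0\quad\text{whenever $L\subset H$ is a flat of codimension two.}
\end{equation}
The same then holds for all flats $L\subset H$: group the hyperplanes containing $L$ by their intersections with $H$.

\begin{theorem}[\cite{Kohno,Hain}]\label{thm:kohno}
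Let $\mathfrak A$ be the algebra of non-commutative power series in variables $X_H$, modulo the closed ideal of the relations \eqref{eq:flat}. The monodromy of $d-\sum X_H\,d\alpha_H/\alpha_H$ identifies $\mathfrak A$ with the completion of $\IC\pi_1(M)$ at its augmentation ideal. A meridian of $H$ is sent to a conjugate of $\exp(2\pi iX_H)$.
\end{theorem}

If $B$ is a small ball about $p\in V$, then $\pi_1(B\cap M)\to\pi_1(M)$ is injective, because it becomes an isomorphism after forgetting the hyperplanes which miss $p$. The same holds for affine arrangements.

\subsection{Ramifications} \label{sub:ram}
For a connected Riemannian manifold $N$, we write $\Ram N$ for the completion of its universal cover $\widetilde N$. We use the following facts on complete length spaces \cite[Chapters II.1--II.4]{BH}.
\begin{itemize}
\item The Euclidean cone over $Y$ is $\CAT(0)$ if and only if $Y$ is $\CAT(1)$. By the same proof, $Y$ is locally $\CAT(1)$ if the cone is locally $\CAT(0)$ away from its apex.
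\item A simply connected, locally $\CAT(0)$ space is $\CAT(0)$.
\item Being $\CAT(0)$ is a closed condition on the distances in quadruples of points.
\end{itemize}
We also use \cite[Theorem 6]{McCord}: a map is a weak homotopy equivalence if it is one over each member of a basis of open sets.

\begin{lemma}\label{lem:sc}
If $\Ram N$ is locally $\CAT(1)$, then it is simply connected.
\end{lemma}

\begin{proof}
Small open balls are contractible, and they meet $\widetilde N$ in dense path-connected sets. By subdivision, every loop is homotopic to a loop in $\widetilde N$.
\end{proof}

\subsection{Patchwork}
The following two results do not require local compactness.

\begin{theorem}[{\cite[Chapter 9]{AKP}}]\label{thm:patch}
Let $Y$ be a complete, locally $\CAT(1)$ length space.
\begin{enumerate}
\item For each local geodesic $\gamma\colon[0,1]\to Y$ there are an open subset $U$ of a complete $\CAT(1)$ space and an open local isometry $U\to Y$ through which $\gamma$ lifts.
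\item If points at distance less than $\pi$ are joined by unique geodesics, depending continuously on their ends, then $Y$ is $\CAT(1)$.
\end{enumerate}
\end{theorem}

\section{Background on Dunkl systems}

\noindent
In this section we develop what we need from \cite{CHL,dBP-H}. Let $V$ be Hermitian and let $\kappa_H>0$ be weights. Choose $a_H\perp H$ with $|a_H|^2=\kappa_H$, and put $\alpha_H=a_H^*$ and $A_H=a_Ha_H^*$.

\begin{definition}
These data are a \emph{Dunkl system} if \eqref{eq:flat} holds. The system is \emph{irreducible} if the $a_H$ span $V$ and cannot be divided into two non-empty, mutually orthogonal sets.
\end{definition}

Each $a_H$ is an eigenvector of the self-adjoint operator $\sum A_H$, which is therefore scalar in the irreducible case.

\medskip\noindent{\it Convention: Dunkl systems are irreducible and scaled so that $\sum A_H=1$.}\medskip

\noindent
For a flat $L$, the hyperplanes containing $L$ split $L^\perp$ into orthogonal irreducible \emph{factors} $V_i$. On $V_i$ the operator $K_L$ is a scalar $\kappa_i>0$, and we divide the weights by $\kappa_i$ to make $V_i$ a Dunkl system. If $L\neq0$, then $\kappa_i<1$, since otherwise all remaining normals would be orthogonal to $V_i$. At a double flat the two normals are orthogonal. At a multiple flat there is a single factor.

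\subsection{The numerical characterisation}

\begin{proposition}[\cite{dBP-H}]\label{prop:numerical}
Let $\cH$ be an arrangement with positive weights such that
\begin{equation}\label{eq:stable}
\sum_H\kappa_H=n,\qquad \sum_{H\supset L}\kappa_H<\codim L\quad\text{for all flats }L\neq0,V .
\end{equation}
Some inner product makes it a Dunkl system, provided that
\begin{equation}\label{eq:quadric}
\sum_H\kappa_H^2+\sum_{L\ \mathrm{multiple}}\Big(\tfrac12\big(\sum_{H\supset L}\kappa_H\big)^2-\sum_{H\supset L}\kappa_H^2\Big)=n .
\end{equation}
Equation \eqref{eq:quadric} holds if there are operators $A'_H$ with kernels $H$, traces $\kappa_H$ and sum $1$ which satisfy \eqref{eq:flat}.
\end{proposition}

\begin{proof}
The function $\sum\kappa_H\log|\alpha_H|^2$ is convex on the space of inner products of determinant one. By \eqref{eq:stable} its slopes at infinity are positive, so it has a minimum. There $\sum A_H=1$, and \eqref{eq:stable} gives irreducibility. Expanding the trace of $(\sum A_H)^2$ gives
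\[ n=\sum_H\kappa_H^2+\sum_{\codim L=2}\Big(\tr K_L^2-\sum_{H\supset L}\kappa_H^2\Big). \]
A double flat contributes at least $0$, with equality exactly when its normals are orthogonal. At a multiple flat, $\tr K_L^2\geq\frac12(\tr K_L)^2$, with equality exactly when $K_L$ is scalar on $L^\perp$. So \eqref{eq:quadric} implies \eqref{eq:flat}.

The same expansion holds for the $A'_H$. At a double flat, two commuting operators of rank one with different kernels have product zero. At a multiple flat, $K'_L$ preserves at least three lines $H/L$, so it is scalar on $V/L$. This gives \eqref{eq:quadric}.
\end{proof}

\subsection{The product}
For a Dunkl system, put $\Omega=\sum A_H\,d\alpha_H/\alpha_H$ and $\nabla^t=d-t\Omega$. This is a flat connection on $TM$. It is torsion-free, because the product
\[ X\circ Y=\Omega(X)Y=\sum_H\frac{\alpha_H(X)\alpha_H(Y)}{\alpha_H(z)}\,a_H \]
on $T_zM=V$ is commutative. The unit of this product is the position vector $z$.

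\begin{lemma}\label{lem:log}
Write $x_\alpha=\alpha(X)/\alpha(z)$ for each of the forms $\alpha=\alpha_H$. Then $|\alpha(X\circ X)/\alpha(z)|\leq C\max_\beta|x_\beta|^2$, with $C$ independent of $z$ and $X$.
\end{lemma}

\begin{proof}
We have $\alpha(X\circ X)=\sum_\beta c_\beta\beta(z)x_\beta^2$ for constants $c_\beta$. The term $\beta=\alpha$ satisfies the bound. Group the other terms by flats of codimension two in $\ker\alpha$. In one group, \eqref{eq:flat} gives $\sum c_\beta\beta=c\alpha$. Fix $\gamma$ in the group and write $\beta=e_\beta\alpha+e'_\beta\gamma$. Then $\beta(z)(x_\beta-x_\gamma)=e_\beta\alpha(z)(x_\alpha-x_\gamma)$, so the group contributes
\[ \alpha(z)\Big(cx_\gamma^2+(x_\alpha-x_\gamma)\sum c_\beta e_\beta(x_\beta+x_\gamma)\Big).\qedhere \]
\end{proof}

\subsection{The local model}\label{sub:model}
Fix $p\neq0$, and let $L$ be the smallest flat containing $p$. Write $w=(x,y)$, with $y=(y_i)$, for points of $L\oplus\bigoplus V_i$. The \emph{model} at $p$ is
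\[ \nabla'=d-t\Omega',\qquad \Omega'=\sum_{H\ni p}A_H\,d\alpha_H/\alpha_H . \]
It is the product of the trivial connection on $L$ and the connections $\nabla^{t\kappa_i}$ of the factors. The field $E'=(1-tK_L)^{-1}w$ satisfies $\nabla'E'=1$. For $0<t\leq1$, the \emph{rotation loop} $e^{i\theta}y_i$ has monodromy $e^{2\pi it\kappa_i}\neq1$ on $V_i$, and $1$ on the other summands. Hence single-valued parallel fields and $1$-forms of the model come from $L$.

\begin{proposition}\label{prop:chart}
For $0<t\leq1$ there is a local biholomorphism $\Psi_t\colon(V,p)\to(V,0)$ with derivative $1$ at $p$, which takes $\nabla^t$ to $\nabla'$ and the field $z$ to $p+(1-t)E'$. For $H\ni p$, the function $(\alpha_H\circ\Psi_t)/\alpha_H$ is a unit. The map $\Psi_t$ is analytic in $t$.
\end{proposition}

\begin{proof}
Put $w=z-p$ and $K=K_L$, and let $R$ be the radial field in $w$. Grade forms by the Lie derivative along $R$. The operators $k-tK$ and $k-t\operatorname{ad}K$, for $k\geq1$, have inverses of norm $O(1/k)$. Since $\Omega(R)-K$ is holomorphic and vanishes at $p$, the equation
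\[ RG-t[K,G]=t(\Omega(R)-K)G,\qquad G(p)=1, \]
has a power series solution, which converges by majorants and is analytic in $t$. In the frame $G$, the connection form of $\nabla^t$ is $-t\Omega'+\Theta$, where $\Theta(R)=0$ and $\Theta$ has only terms $\Theta_k$ of positive degree. Contracting the flatness equation with $R$ gives $(k-t\operatorname{ad}K)\Theta_k=0$. Thus $\Theta=0$.

As $\nabla^t$ is torsion-free, $\theta=G^{-1}dw=\sum_{k\geq1}\theta_k$ is $\nabla'$-closed. By Cartan's formula, $\theta=\nabla's$ for
\[ s=\sum_k(k-tK)^{-1}\theta_k(R)=E'+v,\qquad v=O(|w|^2). \]
Since $\nabla's$ has no pole, $\alpha_H$ divides $\alpha_H(s)$ for $H\ni p$. Hence $\alpha_H(v)/\alpha_H(w)=O(|w|)$.

Let $\gamma$ be the $\nabla'$-geodesic from $w$ with velocity $v(w)$. Lemma~\ref{lem:log}, applied to the factors, shows that $x_\alpha=\alpha(\gamma')/\alpha(\gamma)$ satisfies $|x_\alpha'|\leq C\max|x_\beta|^2$. For small $w$, therefore, $\gamma$ exists up to time $1$ and avoids the hyperplanes. Put $\Psi_t(z)=\gamma(1)$. Then $\alpha_H(\Psi_t)=\alpha_H(w)(1+O(|w|))$ and $\Psi_t=w+O(|w|^2)$. So $\Psi_t$ extends to a local biholomorphism.

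If $\lambda$ is a local $\nabla'$-parallel $1$-form, then $\lambda(E')$ is an affine function with differential $\lambda$. Its pullback is $\lambda(E'+v)=\lambda(s)$, whose differential $\lambda G^{-1}$ is $\nabla^t$-parallel. So $\Psi_t$ identifies the connections. Finally, $\nabla^tz=1-t$. Hence $\Psi_{t*}z-(1-t)E'$ is parallel and single-valued, and its value at $0$ is $p$.
\end{proof}

\begin{lemma}\label{lem:irreducible}
Let $n\geq2$ and $0<t\leq1$. There is no non-zero parallel $1$-form on $M$. If $\cF$ is a flat subbundle other than $0$ and $TM$, then $t=1$ and $\cF=\IC z$.
\end{lemma}

\begin{proof}
Global parallel fields and forms extend over generic points of the hyperplanes by Proposition~\ref{prop:chart}, and so over $V$. Their coefficients are homogeneous of degrees $t$ and $-t$ respectively. Thus the forms vanish, and a non-zero field requires $t=1$. Such a field is linear and tangent to each $H$, so each $\alpha_H$ is an eigenvector of its transpose. Non-orthogonal hyperplanes meet in a multiple flat, so their eigenvalues agree. The field is therefore a multiple of $z$.

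A meridian acts as a complex reflection. It acts trivially on exactly one of $\cF$ and $TM/\cF$, which divides $\cH$ into two types. Meridians generate $\pi_1(M)$, so if only one type occurs, the first paragraph gives the claim. Suppose that both occur.

Let $n=2$. In the chart at a non-zero point of $H$, the line $\cF$ is one of the two coordinate directions. It is also invariant under scaling. So it is spanned by a homogeneous polynomial field $Y$, of degree $d$, with no zeros outside $0$. Comparing residues gives $\nabla^tY=-t\sum'\kappa_H(d\alpha_H/\alpha_H)Y$, summed over those $H$ which act non-trivially on $\cF$. Evaluation on $z$ gives $d-t<0$. So $Y$ is constant, and lies in $H$ or $H^\perp$ for every $H$. This contradicts irreducibility.

Let $n\geq3$, and choose non-orthogonal $H,H'$ of different types. The model at a generic point of $H\cap H'$ has one factor $V_1$, of dimension two and with parameter $t\kappa_1<1$. By the rotation loop and the case $n=2$, the bundle $\cF$ contains $V_1$ or lies in $L$. Either way $H$ and $H'$ have the same type, a contradiction.
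\end{proof}

\section{Dunkl systems of dimension at least three are rigid}

\noindent
This section is devoted to the following theorem. Its proof is linear algebra.

\begin{theorem}\label{thm:rigid}
Consider a Dunkl system with $n\geq3$.
\begin{enumerate}
\item Let the vectors $a'_H$ be sufficiently close to the $a_H$. Suppose that $\{a'_H\mid H\supset L\}$ spans a plane for each flat $L$ of codimension two. Then some $g\in\GL(V)$ takes every line $\IC a_H$ to $\IC a'_H$.
\item If operators $A'_H$ with kernels $H$, traces $\kappa_H$ and sum $1$ satisfy \eqref{eq:flat}, then $A'_H=A_H$.
\end{enumerate}
\end{theorem}

\subsection{Harmonic variations}
By a \emph{plane} we mean $\Pi=L^\perp$ for a flat $L$ of codimension two. We write $H\in\Pi$ if $a_H\in\Pi$. We write $K_\Pi$ for the restriction of $K_L$ to $\Pi$, and $\kappa_\Pi$ for its scalar value when $L$ is multiple.

A \emph{variation} is a family of vectors $b_H\perp a_H$ with $\sum b_Ha_H^*=0$. The variations form the orthogonal complement, in $V^{\cH}$, of the tangent space to the orbit of $(a_H)$ under $\GL(V)\times(\IC^*)^{\cH}$. Given a plane, decompose $b_H=b_H^\pa+b_H^\perp\in\Pi\oplus L$, and put
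\[ u_\Pi=\sum_{H\in\Pi}b_H^\pa a_H^*,\qquad T_\Pi=\Big(\sum_{H\in\Pi}b_H^\perp a_H^*\Big)K_\Pi^{-1},\qquad r_{H,\Pi}=b_H^\perp-T_\Pi a_H . \]
Thus $(r_{H,\Pi})_{H\in\Pi}$ is the component of $(b_H^\perp)$ orthogonal to all families $(Ta_H)$ with $T\colon\Pi\to L$ linear. It vanishes on double planes.

\begin{lemma}\label{lem:garland}
For a variation, all $u_\Pi$ vanish if and only if all $r_{H,\Pi}$ vanish.
\end{lemma}

We call such a variation \emph{harmonic}.

\begin{proof}
For $H\in\Pi$, let $\lambda$ and $\mu$ be the eigenvalues of $K_\Pi$ on $a_H$ and on $\Pi\cap H$; they depend on $H$ and $\Pi$. Applying $\sum A_{H'}=1$ to $a_H$ and to $b_H$ gives
\begin{equation}\label{eq:sums}
1=\kappa_H+\sum_{\Pi\ni H}(\lambda-\kappa_H),\qquad |b_H|^2=\sum_{\Pi\ni H}\mu\,|b_H^\pa|^2 .
\end{equation}
Two distinct normals lie in exactly one plane. In the Hilbert--Schmidt norm we therefore have
\[ 0=\Big\|\sum_Hb_Ha_H^*\Big\|^2=\sum_H\kappa_H|b_H|^2+\sum_\Pi\Big(\|u_\Pi\|^2+\|T_\Pi K_\Pi\|^2-\sum_{H\in\Pi}\kappa_H|b_H|^2\Big). \]
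For both kinds of plane, $\|T_\Pi K_\Pi\|^2=\sum_{H\in\Pi}\lambda(|b_H^\perp|^2-|r_{H,\Pi}|^2)$. Substituting this and \eqref{eq:sums} yields
\[ \sum_\Pi\Big(\|u_\Pi\|^2+\sum_{H\in\Pi}(\mu-\lambda)|b_H^\pa|^2\Big)=\sum_{\Pi\ \mathrm{multiple}}\kappa_\Pi\sum_{H\in\Pi}|r_{H,\Pi}|^2 . \]
On the left, a multiple plane contributes $\|u_\Pi\|^2$. A double plane with members $H,H'$ contributes $\kappa_{H'}|b_H^\pa|^2+\kappa_H|b_{H'}^\pa|^2$. Each contribution is non-negative and vanishes exactly when $u_\Pi=0$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $n\geq3$ and let $b$ be harmonic. If $o_{H,\Pi}=T_\Pi b_H^\pa$ vanishes for all $H\in\Pi$ and all $\Pi$, then $b=0$.
\end{lemma}

\begin{proof}
Call $\Pi$ active if $b_H^\pa\neq0$ for some $H\in\Pi$. Since $u_\Pi=0$, there are then at least two such $H$, and their vectors $b_H^\pa$ span $\Pi$. Hence $T_\Pi=0$, and $b_H\in\Pi$ for all $H\in\Pi$.

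If $b\neq0$, there is an active plane $\Pi$ by \eqref{eq:sums}. Let $H\in\Pi$ with $b_H\neq0$. No other plane $\Pi'\ni H$ is active, since otherwise $b_H\in\Pi\cap\Pi'=\IC a_H$. So $b_H$ is orthogonal to every normal outside $\Pi$. These $b_H$ span $\Pi\neq V$, contradicting irreducibility.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
(1) By the inverse function theorem, we may move $(a'_H)$ in its orbit so that $a'_H-a_H$ is a small variation. Suppose that there is a sequence of non-zero such variations $\beta\to0$. We may assume that $\beta/|\beta|$ tends to a variation $b\neq0$.

For each plane, coplanarity gives $\beta_H^\perp=T'(a_H+\beta_H^\pa)$ with $T'=O(|\beta|)$. So $r(\beta)$ is the orthogonal projection of $(T'\beta_H^\pa)$, and is $O(|\beta|^2)$. It follows that $b$ is harmonic and that $T'/|\beta|\to T_\Pi$. Here and below, $T_\Pi$, $u_\Pi$ and $o$ refer to $b$. We have
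\begin{equation}\label{eq:o}
\sum_{H\in\Pi}o_{H,\Pi}a_H^*=T_\Pi u_\Pi=0 ,
\end{equation}
so the projection fixes $o$, and $r(\beta)/|\beta|^2\to o$. The image of the linear map $r$ is closed. Hence $o=r(e)$ for some variation $e$.

On double planes $b_H^\pa=0$, and so $o=0$ there. Summing over multiple planes and using \eqref{eq:o}, we find
\[ \sum_\Pi\kappa_\Pi\sum_{H\in\Pi}|o_{H,\Pi}|^2=\sum_H\Big\langle\sum_{\Pi\ni H}\kappa_\Pi T_\Pi b_H^\pa,\;e_H\Big\rangle=\sum_H\Big\langle\sum_{H'}b_{H'}a_{H'}^*(b_H),\;e_H\Big\rangle=0 . \]
The second equality uses $u_\Pi=0$ and $b_H\perp a_H$. Lemma~\ref{lem:obstruction} gives $b=0$, a contradiction.

(2) Write $A'_H=(a_H+b_H)a_H^*$. The conditions on the traces and the sum say that $b$ is a variation. The last paragraph of the proof of Proposition~\ref{prop:numerical} shows that $b_H^\pa=0$ on double planes, and that $K_\Pi+u_\Pi$ is scalar on multiple planes. As $\tr u_\Pi=0$, the variation is harmonic.

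For a multiple plane, $K'_L$ is the orthogonal projection to $\Pi$ followed by $\kappa_\Pi(1+T_\Pi)$. By \eqref{eq:flat} it has $a_H+b_H$ as an eigenvector. Hence $b_H^\perp=T_\Pi(a_H+b_H^\pa)$. Since $r=0$, this means that $o=0$, and Lemma~\ref{lem:obstruction} applies. \qed

\section{Flat Hermitian forms}

\noindent
We now turn rigidity into metrics. Call a Dunkl system \emph{unitary} if $\nabla^t$ has a non-zero flat Hermitian form for all small $t>0$. For $n=1$, one such form is $|z|^{-2t}|dz|^2$.

\begin{theorem}\label{thm:unitary}
Every Dunkl system with $n\geq3$ is unitary.
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the variety of tuples $(A'_H)$ of rank one operators with traces $\kappa_H$ which satisfy \eqref{eq:flat}. We claim that, near $A=(A_H)$, it is the conjugation orbit of $A$.

Let $A'$ be close to $A$, and choose normals $a'_H$ to $\ker A'_H$ close to $a_H$. For a multiple flat $L=\Pi^\perp$, the $a'_H$ with $H\supset L$ are eigenvectors of $(K'_L)^*$ with eigenvalues near $\kappa_\Pi$. Only two eigenvalues, counted with multiplicity, are near $\kappa_\Pi$. So these vectors are coplanar. By Theorem~\ref{thm:rigid}(1), we can conjugate to arrange $\ker A'_H=H$. The $A_H$ generate $\End V$ by irreducibility, and so do the $A'_H$. Their sum is central and has trace $n$, so it is $1$. Theorem~\ref{thm:rigid}(2) proves the claim.

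Expand the monodromy $\rho_t$ of $\nabla^t$ as a power series in $t$, and put $\rho'_t=(\rho_t^*)^{-1}$, treating $t$ as real. This representation is trivial modulo $t$. By Theorem~\ref{thm:kohno} it is the monodromy of formal residues $tA'_H(t)$ which satisfy \eqref{eq:flat}. On a meridian, $\rho'_t$ is conjugate both to $\exp(2\pi itA'_H(t))$ and to $\exp(2\pi itA_H)$, by matrices congruent to $1$ modulo $t$. Thus $A'(t)$ is a formal arc in $\mathcal S$ through $A$.

By the claim, this arc lies in the orbit. The orbit map is smooth, so $A'(t)$ and $A$ are conjugate over $\IC[[t]]$. Then so are $\rho'_t$ and $\rho_t$.

The equations for a $\rho_t$-invariant sesquilinear form are linear, with coefficients analytic in $t$. We have found a non-zero formal solution, so all maximal minors vanish identically. Hence there is a non-zero solution for every real $t$. Its Hermitian or anti-Hermitian part gives the required form.
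\end{proof}

\noindent{\it From here to the end of Section~\ref{sec:descent}, the system is unitary.}

\begin{proposition}\label{prop:forms}
There is a real-analytic family $h_t$, $t\in\IR$, of non-zero $\nabla^t$-flat Hermitian forms, where $h_0$ is the given inner product. For $0<t<1$ the form $h_t$ is positive definite and unique up to a scalar. If $n\geq2$, then $\ker h_1=\IC z$.
\end{proposition}

\begin{proof}
We may assume $n\geq2$. Lemma~\ref{lem:irreducible} and Schur's lemma give uniqueness and non-degeneracy for $0<t<1$. The invariant Hermitian forms thus form a line for generic $t$. Since there is only one parameter, this line extends analytically over $\IR$. Choose a section $h_t$ without zeros.

Differentiate the equation $\nabla^th_t=0$ at $t=0$ and integrate around a meridian. This shows that each $A_H$ is self-adjoint for $h_0$. By irreducibility, $h_0$ is a multiple of the inner product, and we normalise the multiple to be $1$. Positivity follows by continuity. At $t=1$ the form $h_1(-,z)$ is parallel, hence zero. Lemma~\ref{lem:irreducible} identifies the kernel.
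\end{proof}

Let $g_t=\re h_t$ for $0\leq t<1$, and put
\[ E=z/(1-t),\qquad \phi_t=h_t(E,E),\qquad S_t=\{z\in M\mid\phi_t(z)=1\}. \]
Since $\nabla^tE=1$, the manifold $(M,g_t)$ is the Riemannian cone over $S_t$. Hence $X_t=\Ram(M,g_t)$ is the Euclidean cone over $Y_t=\Ram S_t$. Replacing $z$ by $\lambda z$ multiplies the matrix of $h_t$ by $|\lambda|^{-2t}$, and $\phi_t$ by $|\lambda|^{2-2t}$. Denote complex derivatives along constant vectors by subscripts. Then
\begin{equation}\label{eq:phi}
\phi_X=h(X,E),\qquad \phi_{X\bar X}=h(X,X),\qquad \phi_{XX}=-t\,h(X\circ X,E).
\end{equation}

\subsection{The forms in a chart}\label{sub:formchart}
Transport $h_t$ to the model at $p\neq0$. The rotation loops show that $L$ and the $V_i$ are orthogonal. In particular, the factors are unitary, including those of dimension two. We mark their data by a superscript $i$. By uniqueness, for $0<t\leq1$,
\begin{equation}\label{eq:product}
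\Psi_{t*}h_t=q_t+\sum c_i(t)\,h^i_{t\kappa_i},
\end{equation}
where $q_t$ is a constant form on $L$. Both $q_t$ and $c_i(t)$ are analytic in $t$, and positive for $t<1$. As $\Psi_{1*}z=p$, we have $\ker q_1=\IC p$ and $c_i(1)>0$. Therefore $\ell_t=q_t(-,p)/(1-t)$ is analytic at $t=1$. For $t<1$ we get
\begin{equation}\label{eq:potential}
\phi_t=\frac{\ell_t(p)}{1-t}+2\re\ell_t(x)+q_t(x,x)+r^2,\qquad r^2=\sum c_i(t)\,\phi^i_{t\kappa_i}(y_i).
\end{equation}

\begin{lemma}\label{lem:compare}
The following hold uniformly for $t$ in a compact subset of $(0,1)$.
\begin{enumerate}
\item $\phi_t$ extends to $V$, continuously in $(z,t)$, and is positive outside $0$.
\item On bounded subsets of $M$ we have $|X|^2\leq C\,h_t(X,X)$.
\item There are positive functions $w_H(z,t)$ with $h_t(X,X)\asymp\sum w_H|\alpha_H(X)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. By homogeneity and compactness it suffices to work near a point $p\neq0$. Then (1) and (2) follow from \eqref{eq:potential} and \eqref{eq:product}. Moreover,
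\[ h_t(X,X)\asymp|X|^2+\sum_{H\ni p}w'_H|\alpha_H(d\Psi_tX)|^2, \]
where the $w'_H$ come from the factors. The sum $\sum w'_H|\alpha_H(z)|^2\asymp r^2$ is bounded, and $\alpha_H(d\Psi_tX)$ is a unit times $\alpha_H(X)$, plus $O(|\alpha_H(z)||X|)$. So we may omit $d\Psi_t$. Since $|X|^2=\sum|\alpha_H(X)|^2$, this gives (3).
\end{proof}

\begin{lemma}\label{lem:localram}
Let $0<t<1$. Small balls about any point of $X_t$, other than the apex, are isometric to balls about the apex of a product $L\times\prod X^i_{t\kappa_i}$. Under the isometry, $\widetilde M$ corresponds to $L\times\prod\widetilde M^i$.
\end{lemma}

\begin{proof}
Represent the point by a Cauchy sequence in $\widetilde M$. By Lemma~\ref{lem:compare}, its projection converges to some $p\neq0$. The sets $U_\epsilon=\{q_t(x,x)+r^2<\epsilon^2\}$ form a basis of neighbourhoods of $p$, and $U_\epsilon\cap M$ is a ball in the model cone. These balls all have the same fundamental group, which injects into $\pi_1(M)$ by Section~\ref{sub:arr}. So each component of the preimage of $U_\epsilon\cap M$ is a universal cover. The sequence eventually lies in one component, and distances near its limit are computed inside that component. The constants $c_i(t)$ are absorbed by dilations.
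\end{proof}

\section{An upper bound for the product}

\noindent
The next inequality is what will make our flow monotone. In this section $n\geq2$, $0<t<1$ and $h=h_t$.

\begin{theorem}\label{thm:bound}
For all $z\in M$ and $X\in V$ we have $|h(X\circ X,z)|\leq h(X,X)$.
\end{theorem}

By continuity, we may assume that $X\in M$ and that the line $z+\zeta X$ meets the hyperplanes at distinct points $\zeta_H$. We work on this line, and put $f(\zeta)=h(X,X)$. By \eqref{eq:product} and homogeneity, $f\asymp|\zeta-\zeta_H|^{-2t\kappa_H}$ near $\zeta_H$, and $f=O(|\zeta|^{-2t})$ at infinity. We shall show that $f$ is the Riesz potential of a positive measure. Define
\[ If(w)=\lim_{\epsilon\to0}\int_{|\zeta-w|>\epsilon}\big(f(\zeta)-f(w)\big)|\zeta-w|^{2t-4}\,dA(\zeta). \]
The operator $-I$ is a positive multiple of $(-\Delta)^{1-t}$. Its fundamental solution is a positive multiple of $|\zeta|^{-2t}$; see \cite[Chapter I]{Landkof}.

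\subsection{A Hodge--Riemann inequality}

\begin{lemma}\label{lem:hodge}
If $w$ is none of the $\zeta_H$, then $If(w)\leq0$.
\end{lemma}

\begin{proof}
Translate so that $w=0$. On the trivial bundle with fibre $V$, the metric $\tilde h=|\zeta|^{2t}h$ is flat for $D=\nabla^t+t\,d\zeta/\zeta$. Both are regular at infinity, because $\sum A_H=1$. On square-integrable $V$-valued $1$-forms, consider the Hermitian form
\[ Q(\sigma,\sigma')=\tfrac i2\int\tilde h(\sigma\wedge\sigma'),\qquad Q(\sigma,\sigma)=\|\sigma^{1,0}\|^2-\|\sigma^{0,1}\|^2 . \]

There is no non-zero square-integrable holomorphic $1$-form. Indeed, such a form is regular at infinity, and is regular at each $\zeta_H$ by Lemma~\ref{lem:compare}(2). At $0$ it has at most a simple pole, since $t<1$. A form on $\IP^1$ with at most one simple pole vanishes.

Let $u$ range over smooth sections with compact support in $\IC\setminus\{0,\zeta_H\}$. A $(1,0)$-form orthogonal to all $(Du)^{1,0}$ is weakly closed, hence holomorphic. So the $(Du)^{1,0}$ are dense among square-integrable $(1,0)$-forms. If $\eta$ is closed and square-integrable, Stokes' theorem gives
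\[ Q(\eta,\eta)=Q(\eta-Du,\eta-Du)\leq\|\eta^{1,0}-(Du)^{1,0}\|^2 . \]
Thus $Q(\eta,\eta)\leq0$.

Near $0$, write $X=\sum_{k\geq0}\zeta^kY_k$ with $\nabla^t$-parallel sections $Y_k$. The section $v=\sum\zeta^{k-1}Y_k/(k-1+t)$ satisfies $Dv=X\,d\zeta/\zeta^2$. Take a cut-off function $\chi$ equal to $1$ near $0$, and put $\eta=X\,d\zeta/\zeta^2-D(\chi v)$. This form is closed and square-integrable, and vanishes near $0$. Stokes' theorem on $|\zeta|>\epsilon$ gives
\[ \int_{|\zeta|>\epsilon}f\,|\zeta|^{2t-4}\,dA=Q(\eta,\eta)-\pi\sum_{k\geq0}\frac{h(Y_k,Y_k)}{k-1+t}\,\epsilon^{2(k-1+t)} . \]
The terms with $k\geq1$ tend to zero with $\epsilon$. The term $k=0$ contributes $\pi f(0)\epsilon^{2t-2}/(1-t)$, which equals $f(0)\int_{|\zeta|>\epsilon}|\zeta|^{2t-4}\,dA$. Hence $If(0)=Q(\eta,\eta)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
We first show that $If\leq0$ as a distribution. Put $f_N=\min(f,N)$. Since $f\to\infty$ at the $\zeta_H$, the second differences
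\[ f_N(w+\zeta)+f_N(w-\zeta)-2f_N(w) \]
are at most $C_N\min(|\zeta|^2,1)$. Their integral against $\frac12|\zeta|^{2t-4}$ is non-positive for every $w$. Where $f(w)<N$ this follows from Lemma~\ref{lem:hodge}, and at any other $w$ the function $f_N$ has a maximum. By Tonelli's theorem, $\int f_N\,I\chi\leq0$ for test functions $\chi\geq0$. Now let $N\to\infty$.

Thus $-If$ is a positive measure. It is finite: since $I\chi=O((1+|\zeta|)^{2t-4})$, its values on the dilates $\chi(\zeta/R)$ stay bounded as $R\to\infty$. For a suitable positive multiple $\nu$ of this measure, the Fourier transform of $f-|\zeta|^{-2t}*\nu$ is supported at $0$. The difference is thus a polynomial. It lies in $L^1+L^q$ for $q>1/t$, so $f=|\zeta|^{-2t}*\nu$.

Put $k=\partial_\zeta^2|\zeta|^{2-2t}/(1-t)^2$. Then $|k|=\frac t{1-t}|\zeta|^{-2t}$ and $\partial_{\bar\zeta}k=\partial_\zeta|\zeta|^{-2t}$. By \eqref{eq:potential}, the distributional second derivatives of $\phi$ on our line are locally integrable. They are $O(|\zeta|^{-2t})$ at infinity, and $\phi_{\zeta\bar\zeta}=f$. Hence $\phi_{\zeta\zeta}-k*\nu$ is entire and lies in $L^1+L^q$, so it vanishes. It follows that $|\phi_{\zeta\zeta}|\leq\frac t{1-t}f$. By \eqref{eq:phi} this is the assertion.
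\end{proof}

\subsection{The bound near $t=1$}

\begin{proposition}\label{prop:end}
There is a constant $C$ such that $|h_t(X\circ X,z)|\leq C(1-t)h_t(X,X)$ whenever $\frac12\leq t<1$ and $h_t(X,z)=0$.
\end{proposition}

\begin{proof}
It suffices to work near a point $p\neq0$. The parameters $t\kappa_i$ of the factors stay in a compact subset of $(0,1)$. By \eqref{eq:phi}, we must show that $|\phi_{XX}|\leq C\,h(X,X)$.

\emph{Step 1: $|\phi_{XX}|\leq C(h(X,X)+|X|^2)$.}
Let primes denote $\zeta$-derivatives of $(x,y)=\Psi_t(z+\zeta X)$. The terms of \eqref{eq:potential} involving $x$ contribute $O(|X|^2)$. A factor contributes a bounded multiple of
\[ \phi^i_{y_i'y_i'}+h^i(y_i'',E^i). \]
The first summand is $O(h(X,X))$ by Theorem~\ref{thm:bound}, which is an equality for factors of dimension one. For $H\ni p$, the function $\alpha_H(y)$ is a unit times an affine function of $\zeta$. Therefore
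\[ |\alpha_H(y'')|\leq C\big(|\alpha_H(y')||X|+|\alpha_H(y)||X|^2\big). \]
By Lemma~\ref{lem:compare}(3), the same inequality holds for the $h^i$-norms of $y_i''$, $y_i'$ and $y_i$. The norms of $y_i$ and $E^i$ are bounded, and Step 1 follows.

\emph{Step 2: $\ell_1(p)\neq0$.}
By \eqref{eq:potential}, the limit of $(1-t)\phi_t$ as $t\to1$ is locally constant on $V\setminus0$. So it is constant, with value $\ell_1(p)$. Suppose that it is zero. Then \eqref{eq:potential} shows that $\phi_t$ converges to a continuous, $\IC^*$-invariant function with complex Hessian $h_1\geq0$ on $M$. This defines a plurisubharmonic function on $\IP(V)$, which must be constant. But $h_1\neq0$.

\emph{Step 3: $|X|^2\leq C\,h(X,X)$ if $h(X,z)=0$.}
In the chart, the hypothesis reads $\ell_t(x')=-h(X,E')$, and $E'$ has bounded norm. So $q_t(x',x')+|\ell_t(x')|^2\leq C\,h(X,X)$. By Step 2, the form on the left is positive definite for all $t\in[\frac12,1]$. This bounds $x'$, and Lemma~\ref{lem:compare}(2) bounds $y'$.
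\end{proof}

\section{The descending flow}

\noindent
The metrics $g_t$ are not comparable as they stand. In this section we identify the links $S_t$ in such a way that they form a descending chain. Again $n\geq2$.

\begin{theorem}\label{thm:flow}
There are diffeomorphisms $\Phi_{s,t}\colon S_s\to S_t$, for $0<s\leq t<1$, which are compatible with composition and satisfy
\[ \Big(\frac{1-t}{1-s}\Big)^2g_s\leq\Phi_{s,t}^*g_t\leq g_s . \]
If $s$ is sufficiently close to $1$, then also $\Phi_{s,t}^*g_t\leq\big(\frac{1-t}{1-s}\big)^{1/2}g_s$.
\end{theorem}

We identify real tangent vectors with elements of $V$, and denote $t$-derivatives by dots. The maps will be the flow of the following field on $M\times(0,1)$:
\[ D=\partial_t-\tfrac14\grad\dot\phi-\frac{E}{2(1-t)} . \]
Let $k$ be the derivative of the family $g_t$ along this flow.

\begin{lemma}\label{lem:variation}
We have $D\phi=0$ and $(1-t)\,k(X,X)=\re h(X\circ X,z)-h(X,X)$.
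\end{lemma}

\begin{proof}
Differentiating $d\phi(z)=2(1-t)\phi$ in $t$ gives $d\dot\phi(E)=2\dot\phi-2\phi/(1-t)$. Together with $\grad\phi=2E$, this gives $D\phi=0$.

By \eqref{eq:phi} we have $\phi_{XX}+t\,\partial\phi(X\circ X)=0$. Differentiating in $t$ gives $(\nabla^t\partial\dot\phi)(X,X)=-h(X\circ X,E)$. Also $\dot\phi_{X\bar X}=\dot g(X,X)$. Hence
\[ \Hess\dot\phi(X,X)=2\dot g(X,X)-2\re h(X\circ X,E). \]
Now substitute this into $k=\dot g-\frac12\Hess\dot\phi-g/(1-t)$.
\end{proof}

Theorem~\ref{thm:bound} now gives
\begin{equation}\label{eq:k}
-2g/(1-t)\leq k\leq0 .
\end{equation}

\begin{lemma}\label{lem:complete}
Every trajectory of $D$ exists for all $t\in(0,1)$.
\end{lemma}

\begin{proof}
Suppose that a trajectory cannot be continued, forwards or backwards, to a time $T\in(0,1)$. Since $\phi$ is constant along it, it accumulates as $t\to T$ at a point $p\neq0$ of some hyperplane. Use the coordinates $(x,y)=\Psi_t(z)$ at $p$. For small $x_0\in L$, put
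\[ f=\tfrac12\big(q_t(x-x_0,x-x_0)+r^2\big),\qquad u=\grad f,\qquad F=Df . \]
We claim that there is a real linear function $\lambda$ on $L$, depending on $x_0$ and $t$, with
\begin{equation}\label{eq:linear}
|F-\lambda(x-x_0)|\leq Cf .
\end{equation}
Here $C$ and the neighbourhood of $p$ are independent of $x_0$ and of $t$ near $T$.

For each $t$ we have $|df|^2=2f$ and $\Hess f=g$. Differentiating these identities along $D$ gives
\begin{align*}
uF-F&=\tfrac12k(u,u),\\
\Hess F(Y,Y)&=k(Y,Y)+(\nabla_Yk)(Y,u)-\tfrac12(\nabla_uk)(Y,Y).
\end{align*}
Fix $t$. Let $\delta_\epsilon$ be the metric dilation by $\epsilon\leq1$ generated by $u$, and put $F_\epsilon=\epsilon^{-1}F\circ\delta_\epsilon$. The first identity and \eqref{eq:k} give $|\partial_\epsilon F_\epsilon|\leq Cf$. So $F_\epsilon$ converges to a function $F_0$, homogeneous of degree one, with $|F-F_0|\leq Cf$.

By the second identity, $\Hess F_\epsilon$ is $\epsilon$ times a fixed linear differential operator applied to the bounded tensors $\epsilon^{-2}\delta_\epsilon^*k$. Hence $\Hess F_0=0$ as a distribution. So $dF_0$ is parallel and single-valued, and comes from $L$ by Section~\ref{sub:model}. This proves \eqref{eq:linear}.

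First take $x_0=0$. Evaluating \eqref{eq:linear} on a fixed closed ball in $M$ shows that $\lambda$ is bounded for $t$ near $T$. Thus $Df$ is bounded near $p$. Since $f\to0$ along a sequence of times tending to $T$, the trajectory eventually stays in the chart.

Next apply \eqref{eq:linear} at a point with $x=x_0$. There it says $|D(r^2)|\leq Cr^2$. As $x_0$ is arbitrary, this holds along the trajectory. By Gronwall's inequality, $r$ is bounded away from zero, so the trajectory cannot accumulate at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The flow exists by Lemma~\ref{lem:complete}, and preserves $\phi$ by Lemma~\ref{lem:variation}. Integrating \eqref{eq:k} gives the first pair of inequalities.

A vector tangent to $S_t$ has the form $X=X_0+iaz$, with $a\in\IR$ and $h(X_0,z)=0$. As $z$ is the unit of the product,
\[ h(X\circ X,z)=h(X_0\circ X_0,z)-a^2h(z,z). \]
By Proposition~\ref{prop:end}, its real part is at most $\frac12h(X,X)$ for $t$ close to $1$. Then $k\leq-g/(2(1-t))$ on $S_t$, and we integrate again.
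\end{proof}

\section{Contractibility and curvature by descent}\label{sec:descent}

\noindent
We come to the metric counterpart of the argument of \cite{BPP}. An \emph{$a$-homotopy} is a homotopy, with fixed ends, through $a$-Lipschitz paths $[0,1]\to Y$.

\subsection{The descent criterion}

\begin{lemma}\label{lem:straighten}
Let $Y$ be a complete, locally $\CAT(1)$ length space and let $a\leq b<\pi$. Every $a$-Lipschitz path $c$ is $a$-homotopic to a local geodesic $\bar c$, with $\bar c=c$ if $c$ is a local geodesic. Paths which are $b$-homotopic have the same $\bar c$. In particular, $b$-homotopic $a$-Lipschitz paths are $a$-homotopic.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the space of constant-speed local geodesics of length less than $\pi$, with the uniform metric. In a $\CAT(1)$ space, such a path is the unique geodesic between its ends. Its dependence on the ends is locally Lipschitz, with a constant which is uniform for lengths at most $b$. By Theorem~\ref{thm:patch}(1), the endpoint map $\mathcal G\to Y\times Y$ is therefore a local homeomorphism whose local inverses satisfy the same bound. Along these inverses, length is locally $1$-Lipschitz in each end.

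Lift $s\mapsto(c(0),c(s))$ to a path $\gamma_s$ in $\mathcal G$, starting at the constant geodesic. While it exists, $\gamma_s$ has length at most $as$ and is uniformly Lipschitz in $s$. So it converges at the end of any interval of existence. The limit is a local geodesic, as one checks in small convex balls. Thus the lift exists on $[0,1]$, and we put $\bar c=\gamma_1$.

Traversing $\gamma_s$ during $[0,s]$ and then following $c$ defines an $a$-homotopy from $c$ to $\bar c$. If $c\in\mathcal G$, its initial segments form the lift. Invariance under $b$-homotopies is the monodromy theorem for local homeomorphisms of Hausdorff spaces.
\end{proof}

\begin{theorem}\label{thm:descent}
Let $d_t$, $t\in[t_0,1)$, be complete, locally $\CAT(1)$ length metrics on a simply connected space $Y$. Suppose that
\begin{enumerate}
\item $d_t\leq d_s\leq e^{\lambda(t)-\lambda(s)}d_t$ for $s\leq t$, where $\lambda$ is continuous;
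\item $d_t\leq\epsilon(t)\,d_{t_0}$, where $\epsilon(t)\to0$ as $t\to1$.
\end{enumerate}
Then each $(Y,d_t)$ is $\CAT(1)$, and all homotopy groups of $Y$ vanish.
\end{theorem}

\begin{proof}
The hypotheses persist when $t_0$ is increased, so it suffices to treat $d_{t_0}$. Let $c,c'$ be local geodesics for $d_{t_0}$ with the same ends and with lengths at most $a<\pi$. By (1), they are $a$-Lipschitz for every $d_t$.

Choose a homotopy between them, and replace its paths by broken geodesics on a fine fixed subdivision. By compactness this is a $b$-homotopy for some finite $b$. By (2), it is an $a$-homotopy for some $d_T$.

Choose $t_0<t_1<\dots<t_N=T$ with $a\,e^{\lambda(t_{j+1})-\lambda(t_j)}<\pi$ for all $j$. An $a$-homotopy for $d_{t_{j+1}}$ is then a $b'$-homotopy for $d_{t_j}$, with $b'<\pi$. Lemma~\ref{lem:straighten} replaces it by an $a$-homotopy for $d_{t_j}$. After $N$ steps, $c$ and $c'$ are $a$-homotopic for $d_{t_0}$. By the same lemma, they are equal.

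So the endpoint map of $\mathcal G$ is injective. Straightening almost shortest paths shows that points at distance less than $\pi$ are joined by a geodesic. It is unique and depends continuously on its ends, so Theorem~\ref{thm:patch}(2) applies.

Finally, the image of a sphere in $Y$ is bounded. For $t$ close to $1$ it lies in a $d_t$-ball of radius less than $\pi/2$, and such a ball is contractible.
\end{proof}

\subsection{The ramified cones}

\begin{theorem}\label{thm:cones}
Consider a unitary Dunkl system, for example any Dunkl system with $n\geq3$. Then $M$ is aspherical, and $X_t=\Ram(M,g_t)$ is $\CAT(0)$ for $0\leq t<1$.
\end{theorem}

\begin{proof}
Let $t>0$ first, and use induction on $n$. For $n=1$ we have $Y_t=\IR$. Let $n\geq2$. By Lemma~\ref{lem:localram} and induction, $X_t$ is locally $\CAT(0)$ away from its apex. So $Y_t$ is locally $\CAT(1)$, and it is simply connected by Lemma~\ref{lem:sc}.

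The maps of Theorem~\ref{thm:flow} lift to the universal covers and extend to the completions. They present the $Y_t$ as a family satisfying the hypotheses of Theorem~\ref{thm:descent}. Hence $Y_t$ is $\CAT(1)$ and weakly contractible, and $X_t$ is $\CAT(0)$.

The small balls of Lemma~\ref{lem:localram} are contractible. They meet $\widetilde M$ in sets homotopy equivalent to $\prod\widetilde M^i$, which are contractible by induction. So the inclusion of $\widetilde M$ into the complement $Y_t\times\IR_{>0}$ of the apex is a weak equivalence. Thus $M$ is aspherical.

For $t=0$, it suffices to show that the $g_t$-distances on $\widetilde M$ converge pointwise to the $g_0$-distances. We have $h_t\to h_0$ on compact subsets of $M$, which gives the upper estimate. The lower estimate follows once we know that $h_t\geq(1-o(1))h_0$ uniformly on each bounded set $B\subset M$.

Fix $X\in M$, and take $R$ so large that the circles $z+\zeta X$, with $z\in B$ and $|\zeta|=R$, lie in a compact subset of $M$. The squared $h_t$-norm of a constant covector is plurisubharmonic on $M$, and it is bounded near the hyperplanes by Lemma~\ref{lem:compare}(2). Its value at $z$ is therefore at most its maximum on the circle. This gives the required inequality.
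\end{proof}

\begin{corollary}\label{cor:lattice}
Let $\cH$ be an arrangement in $\IC^n$, $n\geq3$, which admits positive weights satisfying \eqref{eq:stable} and \eqref{eq:quadric}. Then its complement is aspherical. Up to linear equivalence, only finitely many arrangements in $\IC^n$ have the same intersection lattice.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:numerical}, every realisation of the lattice is a Dunkl system. Theorem~\ref{thm:cones} gives asphericity. By Theorem~\ref{thm:rigid}(1), every $\GL(V)$-orbit in the variety of realisations is open. A variety has finitely many connected components.
\end{proof}

\section{The ramification of $\IC\IP^m$}

\noindent
Let $g$ be a non-negatively curved polyhedral K\"ahler metric on $\IC\IP^m=\IP(V)$, inducing the usual topology, whose singular set is a hyperplane arrangement $\cH$. We assume $m\geq3$. Write $P^\circ$ for the regular locus, and $H^\circ$ for the set of points of $\IP(H)$ which lie on no other hyperplane. We first identify $g$ with the endpoint $t=1$ of a Dunkl pencil.

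\subsection{The Levi-Civita connection}
The following regularity statement is closely related to the analysis in \cite{dBP-CP}.

\begin{lemma}\label{lem:residue}
The Levi-Civita connection has a logarithmic pole along each $H^\circ$. Its residue extends holomorphically to $\IP(H)$, kills $T\IP(H)$, and has constant trace $-\kappa_H\in(-1,0)$. Moreover, $g$ is bounded below by a smooth metric, and the strict inequalities in \eqref{eq:stable} hold.
\end{lemma}

\begin{proof}
For reasons of dimension, some point of $H^\circ$ is interior to a face of real codimension two. Near it, $g$ is the product of $\IR^{2m-2}$ and a cone of angle $2\pi(1-\kappa_H)<2\pi$. The complex structure commutes with the holonomy, so it preserves both factors. Thus $g=|dx|^2+|y|^{-2\kappa_H}|dy|^2$, where $(x,y)$ is a homeomorphism which is holomorphic off $H$. It is therefore a holomorphic chart.

In this chart the pole and the residue are as stated. These properties spread along $H^\circ$, by the identity theorem for the Laurent coefficients of the connection. The residue is non-resonant, so $g$ is comparable to the same model at every point of $H^\circ$.

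The squared norm of a coordinate covector is plurisubharmonic on $P^\circ$ and locally bounded along each $H^\circ$. Plurisubharmonic functions extend across analytic sets of codimension two. So this norm is locally bounded everywhere, which is the lower bound on $g$.

Now blow up a flat $\IP(L)$ of codimension two near a generic point $p$. Let $y=0$ be a local equation of the exceptional divisor, at a point off the strict transforms. The function $d_g(p,-)^2$ is a continuous K\"ahler potential near $p$, since $g$ is polyhedral. For a coordinate field $X$, the function $g(X,X)$ is plurisubharmonic. Its mean over a ball of radius $c|y|$ in $P^\circ$ is at most $C|y|^{-2}$ times the oscillation of the potential on a ball of twice that radius. So the metric on the pulled-back tangent bundle is bounded below and is $o(|y|^{-2})$.

Diagonalising the monodromy gives a logarithmic extension of this flat bundle, with a frame of squared norms $|y|^{-2\lambda_j}$, where $0\leq\lambda_j<1$. Its sections are exactly those of squared norm $o(|y|^{-2})$. The sections of its dual are exactly the bounded ones. Our two bounds therefore identify it with the pulled-back tangent bundle. By Hartogs' theorem, the connection is logarithmic along the whole normal crossing divisor in the blow-up. Hence its residue along $H$ extends over $p$, and by Hartogs' theorem over all of $\IP(H)$.

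Finally, taking the trace of the connection shows that the volume density is locally comparable to $\prod|\alpha_H|^{-2\kappa_H}$. The volume is finite, and integrability at a generic point of a flat is the corresponding inequality in \eqref{eq:stable}.
\end{proof}

\begin{proposition}\label{prop:dunkl}
For some inner product, $(V,\cH,\kappa)$ is a Dunkl system. The pullback of $g$ to $M$ is the real part of a $\nabla^1$-flat Hermitian form with kernel $\IC z$.
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the bundle on $\IP(V)$ with fibres $V/\IC z$. Its pullback to $V\setminus0$ is identified with that of the tangent bundle. The Euler sequence gives $H^0(\IP(H),\mathcal Q)=V$. So minus the residue along $H$ is induced by an operator $A'_H\in\End V$ with kernel $H$ and trace $\kappa_H$. Put $\Omega'=\sum A'_H\,d\alpha_H/\alpha_H$.

For constant vectors $X$ and $Y$, the covariant derivative of $[Y]\in V/\IC z$ along $X$ has the same poles as $-[\Omega'(X)Y]$. The difference is homogeneous of degree $-1$, so it lies in $H^0(\IP(V),\mathcal Q(-1))=0$. Differentiating $[z]=0$ now gives $X-\sum A'_HX\in\IC z$ for all $z\in M$. Thus $\sum A'_H=1$, and $d-\Omega'$ induces the Levi-Civita connection on $V/\IC z$.

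The curvature of $d-\Omega'$ therefore takes values in $\IC z$. Take its residue along $H$, and then along a flat $L\subset H$ of codimension two. This shows that $[A'_H,K'_L]$ has image in $\IC z$ for generic $z\in L$. Since $\dim L=m-1\geq2$, the commutator vanishes.

Proposition~\ref{prop:numerical} now provides the inner product, and Theorem~\ref{thm:rigid}(2) gives $A'_H=A_H$.
\end{proof}

\subsection{The conjecture of Panov and Petrunin}

\begin{theorem}\label{thm:main}
Let $g$ be a non-negatively curved polyhedral K\"ahler metric on $\IC\IP^m$, $m\geq3$, whose singular set is a hyperplane arrangement. Then $\Ram P^\circ$ is $\CAT(0)$, and the inclusion $\widetilde P^\circ\to\Ram P^\circ$ is a homotopy equivalence. In particular, $P^\circ$ is aspherical.
\end{theorem}

\begin{proof}
The Dunkl system of Proposition~\ref{prop:dunkl} is unitary by Theorem~\ref{thm:unitary}. Hence so are its factors at any $p\neq0$. The argument of Section~\ref{sub:formchart} writes the pullback of $g$, in the chart $\Psi_1$, as $q+\sum c_ih^i_{\kappa_i}$ with $c_i>0$ and $\ker q=\IC p$.

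Choose a complement $L'$ to $\IC p$ in $L$. The slice $x\in L'$ is transverse to $\Psi_{1*}z=p$, so it gives a chart of $\IC\IP^m$ at $[p]$. In this chart $g$ is the product of a Euclidean metric on $L'$ and the cone metrics of the factors, whose parameters are $\kappa_i<1$.

Some member of $\cH$ misses $p$, and sending it to infinity makes $P^\circ$ the complement of an affine arrangement. So the local fundamental group at $[p]$ injects into $\pi_1(P^\circ)$. Cauchy sequences in $\widetilde P^\circ$ project to convergent sequences by Lemma~\ref{lem:residue}. The proof of Lemma~\ref{lem:localram} now identifies small balls in $\Ram P^\circ$ with balls about the apex of $L'\times\prod X^i_{\kappa_i}$.

By Theorem~\ref{thm:cones}, these balls are $\CAT(0)$ and meet $\widetilde P^\circ$ in contractible sets. The space $\Ram P^\circ$ is simply connected by Lemma~\ref{lem:sc}, so it is $\CAT(0)$ and contractible. The inclusion of $\widetilde P^\circ$ is a weak equivalence by Section~\ref{sub:ram}. Thus the manifold $\widetilde P^\circ$ is contractible too, and the inclusion is a homotopy equivalence.
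\end{proof}

\appendix
\section{Examples}

\noindent
We illustrate the flow and the numerical criterion in three familiar cases.

\subsection{The line}
For $n=1$ we have $g_t=dr^2+(1-t)^2r^2d\theta^2$. The flow fixes $r$ and $\theta$, and Theorem~\ref{thm:bound} is an equality. The ramified link is $\IR$, scaled by $1-t$.

\subsection{Particles with masses}
Take masses $\mu_0,\dots,\mu_n>0$ with sum $1$. Give $V=\{z\in\IC^{n+1}\mid\sum\mu_iz_i=0\}$ the squared norm $\sum\mu_i|z_i|^2$, and give the hyperplane $z_i=z_j$ the weight $\mu_i+\mu_j$. This is the Lauricella system of \cite{CHL}. The factors at a point correspond to clusters of colliding particles, and the scalar of a factor is the mass of its cluster. For unequal masses, the reflections in the hyperplanes need not preserve the arrangement.

\subsection{The dual Hesse arrangement}
This arrangement has nine lines in $\IC\IP^2$, with twelve triple points and no double points. The weights $\kappa_H=\frac13$ satisfy \eqref{eq:stable}. The left side of \eqref{eq:quadric} is $1+12(\frac12-\frac13)=3$, as required.

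\end{document}
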